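\documentclass[11pt,draftclsnofoot,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sT}{\mathsf{T}}
\begin{document}
\title{On a Finite Relay Channel Whose Capacity Is an Uncomputable Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a single discrete memoryless relay channel, with three nodes, finite alphabets and rational transition probabilities, whose capacity is an uncomputable real number. The capacity is found exactly. For every recursively enumerable set $\cA$ there is a channel whose capacity is a dyadic rational plus $\sum_{e\in\cA}2^{-f(e)}$, with $f$ computable and strictly increasing. When $\cA$ is the halting set, the binary digits of the capacity list the Turing machines that halt. Hence the Turing degrees of relay channel capacities are exactly the recursively enumerable degrees. There is also one relay channel, and so one two-way relay channel, for which every single-letter formula fails, whatever the sizes of its auxiliary alphabets, and every effective family of upper bounds leaves a gap. The main step is a converse showing that any code for our channel is close to forwarding uncoded packets along fixed permutations of time, with an error linear in the rate that the code loses. The source of undecidability is the negative solution of the Aldous--Lyons conjecture.
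\end{abstract}

\section{Introduction}
In the relay channel, a terminal $T_1$ sends a message to a terminal $T_2$ with the help of one relay node. In the two-way relay channel, $T_2$ also has a message for $T_1$. Both models go back to van der Meulen \cite{vdM}. We study their discrete memoryless, full-duplex versions.

Cover and El Gamal \cite{CEG} gave the cut-set bound and the decode and forward and compress and forward strategies. These settle the degraded \cite{CEG} and semideterministic \cite{EGA} cases, and upper bounds stronger than the cut-set bound are now available \cite{EGGN}. For the two-way channel, Vaze and Heath \cite{VH} found the capacity scaling law with many relays and the diversity-multiplexing tradeoff with one full-duplex relay, and recorded the capacity region as open. Without a direct link, the Gaussian region is known to within half a bit \cite{NCL}. A general formula for the one-way capacity was proposed in 2026 \cite{Ponniah} and refuted shortly afterwards \cite{Shiu}. What is known in general is a limiting expression, which approaches the capacity from below. The question is whether anything matches it from above.

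Negative answers to such questions are known in other settings. Network coding on large networks is undecidable \cite{Li}. No algorithm approximates the capacity of finite-state channels \cite{EPG,BSP1}, or certain entanglement-assisted capacities \cite{Mestel,BMZ}. These are statements about infinite families of instances, and they leave open that each single channel has a formula of its own. An uncomputable capacity is known for a compound channel with infinitely many states \cite{BSP2}, whose description is infinite. We know of no earlier example among finitely described three-node relay channels.

We show that for every recursively enumerable (r.e.) set $\cA$ of positive integers there is a finite relay channel with rational transition probabilities and capacity
\begin{equation}\label{main}
C=C_0+\sum_{e\in\cA}2^{-f(e)},
\end{equation}
where $C_0$ is a dyadic rational and $f$ is computable and strictly increasing. Taking for $\cA$ the halting set gives one channel whose capacity no algorithm can compute.

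The closest result in form is the theorem of Hochman and Meyerovitch \cite{HM}, that the entropies of two-dimensional shifts of finite type are the nonnegative reals approximable from above. From it we borrow the idea of writing digits as densities in a hierarchy, and from the theory of tilings \cite{Robinson} the local checking of a computation. A capacity is approximable from below, so tilings alone cannot make it uncomputable. We use instead the theorem of Bowen, Chapman, Lubotzky and Vidick \cite{BCLV,BCV} on permutations of finite sets, which builds on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}.

In our channel, noise decides which of several packets the relay receives. The relay must forward everything it receives, and it is penalized whenever it sends a packet that $T_1$ has not offered at that moment. Since $T_1$ does not know the noise, this turns out to force uncoded forwarding along permutations of time, and the channel can then test relations among the permutations. The step that identifies the permutations is a dictatorship test in the sense of \cite{Hastad}, analyzed with \cite{FKN,ADFS}.

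To obtain an exact capacity we need the distance from this structure to be \emph{linear} in the lost rate. An additive error, a square root, or the logarithm in Fano's inequality would hide all but finitely many terms of \eqref{main}. Proving the linear bound is the main work of the paper.

{\it Notation:} Logarithms are to base $2$, and $h_2$ is the binary entropy function. We write $\Z_4$ for the integers modulo $4$ and $\mathbf 1\{\cdot\}$ for an indicator. A real number is approximable from below (above) if some algorithm lists rationals whose supremum (infimum) is that number. It is computable if both hold.

{\it Organization:} Section \ref{sec:model} defines permutation systems and builds a relay channel from any such system. Section \ref{sec:ach} gives a coding scheme, and Section \ref{sec:upper} a matching upper bound. Section \ref{sec:system} constructs a system that encodes $\cA$. Section \ref{sec:main} proves \eqref{main} and its consequences, and Section \ref{sec:conc} concludes.

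\section{System and Channel Model}\label{sec:model}
This section fixes the communication model and then describes our channel.

\subsection{System Model}
A relay channel is a stochastic matrix $p(y,y_r|x,x_r)$ on finite alphabets. Terminal $T_1$ maps a uniform message $M$ to a codeword $X^n$. The relay's input at time $t$ is a function of its outputs before time $t$, and $T_2$ decodes from $Y^n$. The capacity $C$ is the supremum of the rates achievable with vanishing average error probability. Encoders may be taken to be deterministic. By Fano's inequality and coding over blocks,
\begin{equation}\label{multi}
C=\sup_n\frac1n\max I(X^n;Y^n),
\end{equation}
where the maximum is over input distributions and relay functions. So $C$ is approximable from below when the transition probabilities are rational.

A two-way relay channel is a matrix $p(y_1,y_2,y_r|x_1,x_2,x_r)$. If $x_2$ and $y_1$ take a single value, it is a relay channel, with capacity region $[0,C]\times\{0\}$.

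\subsection{Permutation Systems}
A \emph{system} $\cS$ has permutation symbols $\pi_1,\dots,\pi_g$, bit symbols $b_1,\dots,b_g$, and finitely many constraints of the following forms:
\begin{itemize}
\item[(P)] $\pi_i\pi_jx=\pi_lx$;
\item[(B)] $b_i(x)=b_j(\pi_lx)$;
\item[(E)] if $b_i(x)=1$ then $\pi_lx=x$;
\item[(C)] a disjunction of at most three literals in $b_1(x),\dots,b_g(x)$.
\end{itemize}
An \emph{assignment} consists of a finite nonempty set $V$, permutations $\pi_i$ of $V$, and functions $b_i:V\to\{0,1\}$. A point $x$ is a \emph{defect} if some constraint fails at $x$. It is \emph{marked} if $b_1(x)=1$.

We say that $\cS$ has \emph{density} $\alpha$ if both of the following hold.
\begin{enumerate}
\item There is a sequence of assignments in which the fraction of defects tends to $0$ and the fraction of marked points tends to $\alpha$.
\item There is a constant $c$ such that every assignment satisfies
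\begin{equation}\label{density}
\#\text{marked points}\le\alpha|V|+c\cdot\#\text{defects}.
\end{equation}
\end{enumerate}

\subsection{Channel and Signal Model}
Fix a system $\cS$ with a density, and an integer $s\ge1$. A \emph{label} is a vector $(b_1,\dots,b_g)\in\{0,1\}^g$ that satisfies all constraints (C). It is marked if $b_1=1$.

The channel has $d$ parallel \emph{lanes}. There are $3(g+1)$ \emph{basic} lanes, named $\rho_i,\sigma_i,\tau_i$ for $0\le i\le g$, with index set $I_k=\Z_4$. There are $d_0$ \emph{checking} lanes, listed below, with index set $I_k=\Z_4^2$. Number the lanes $1,\dots,d$, with the checking lanes first. Lane $k$ has \emph{weight} $w_k=2^{k-1}$ and carries packets of $L_k=w_kL$ bits, where $L=2^{d+11}$. Put
\[
w=\sum_kw_k,\qquad W=\sum_kL_k,\qquad N=\sum_k|I_k|L_k .
\]

{\bf Inputs.} Terminal $T_1$ sends a label $\ell$, a bonus bit, and for each lane two tables of packets indexed by $I_k$, the \emph{data table} $u_k$ and the \emph{offer table} $v_k$. The relay sends a label $\ell'=(b'_1,\dots,b'_g)$, a symbol $\kappa(k)\in\Z_4$ for each basic lane, and a packet $z_k$ for each lane.

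{\bf Indices.} The channel draws independent uniform $\xi,\eta\in\Z_4$, and an independent bit $\zeta$ that equals $1$ with probability $2^{-s}$. For each lane it computes a \emph{read index} $p_k$ and a \emph{send index} $q_k$. In a basic lane, $q_k=\kappa(k)$, while $p_k=\xi$ in the lanes $\rho_i$ and $p_k=\eta$ in the lanes $\sigma_i,\tau_i$. A checking lane has a \emph{carrier} $\rho$, one of the lanes $\rho_i$, and
\[
p_k=(\xi,\theta),\qquad q_k=(\kappa(\rho),\theta').
\]
Let $\mathcal P$ consist of the triples $(i,j,l)$ of the constraints (P), together with $(0,l,l)$ and $(l,0,l)$ for $0\le l\le g$. Let $\mathcal B$ consist of the triples of the constraints (B), together with $(i,i,0)$ for $1\le i\le g$. The checking lanes are as follows, where $[b\,;x_0,x_1]$ stands for $x_b$.
\begin{center}
\begin{tabular}{c|c|c|c|c}
kind & one lane for each & carrier & $\theta$ & $\theta'$\\ \hline
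1 & $0\le i\le g$ & $\rho_i$ & $\eta$ & $\kappa(\sigma_i)$\\
2 & $(i,j,l)\in\mathcal P$ & $\rho_j$ & $\kappa(\sigma_i)$ & $\kappa(\tau_l)$\\
3 & $(i,j,l)\in\mathcal B$ & $\rho_l$ & $[b'_j\,;\eta,\kappa(\sigma_0)]$ & $[b'_i\,;\kappa(\sigma_l),\kappa(\tau_l)]$\\
4 & constraint (E) with $(i,l)$ & $\rho_0$ & $\eta$ & $[b'_i\,;\kappa(\sigma_0),\kappa(\sigma_l)]$
\end{tabular}
\end{center}

{\bf Outputs.} The relay receives $\xi$, $\eta$, and the packet $u_k(p_k)$ of each lane. Terminal $T_2$ receives $\xi,\eta,\zeta$, every $z_k$, and the remaining data packets $u_k(p_k+a)$, $a\in I_k\setminus\{0\}$, listed by $a$. These packets total $N$ bits.

A channel use is a \emph{failure} if $\ell'\ne\ell$, or if $z_k\ne v_k(q_k)$ for some $k$. Terminal $T_2$ also receives the bonus bit, which is replaced by a fresh fair bit when the use is \emph{jammed}. A use is jammed if it is a failure, or if $\zeta=1$ and $\ell$ is unmarked.

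All transition probabilities are dyadic rationals. Write $C(\cS,s)$ for the capacity. We call a pair (time, lane) a \emph{read slot} when we refer to its read index, and a \emph{send slot} when we refer to its send index.

\section{Store and Forward Strategy}\label{sec:ach}
In the strategy of this section, the relay stores each packet and later sends it unchanged, at a time dictated by an assignment.

\begin{lemma}\label{lem:ach}
If $\cS$ has density $\alpha$, then $C(\cS,s)\ge N+1-2^{-s}(1-\alpha)$.
\end{lemma}
\begin{IEEEproof}
Take an assignment on $V$ with a small fraction of defects and with marked fraction close to $\alpha$. Where a constraint (C) fails, replace the bits by any label. This multiplies the number of defects by at most $g+1$. Let $\pi_0$ be the identity.

Index time by pairs $(x,j)$ with $x\in V$ and $1\le j\le J$, in order of increasing $j$. At time $(x,j)$, both $T_1$ and the relay use the label of $x$. Lanes $\rho_i$ and $\sigma_i$ point to the time $(\pi_ix,j-1)$, and lane $\tau_i$ points to $(\pi_ix,j-2)$. The relay sets $\kappa(k)$ to the read index of lane $k$ at the time pointed to, or to $0$ if there is no such time. A checking lane points where its carrier does.

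Call a send slot at time $(x,j)$ \emph{live} if $j\ge3$ and $x$ is not a defect. Its \emph{partner} is the read slot of the same lane at the time pointed to. Distinct live slots have distinct partners. A live slot and its partner have equal indices for every value of the noise. For basic lanes and for kind 1 this holds by definition, and for kinds 2, 3 and 4 it is the constraint (P), (B) or (E) at $x$.

Terminal $T_1$ fills the data table of each partner with message bits and copies it into the offer table of the live slot. All other tables are zero. The relay sends the stored packet in each live slot, and zero elsewhere. No failure occurs.

Terminal $T_2$ knows the noise, hence all read indices, and it recovers every filled data table. It also knows which uses are jammed. So the bonus bits pass through an erasure channel, with erasure probability $0$ at marked times and $2^{-s}$ at the others. Letting $J\to\infty$ and then improving the assignment gives the stated rate.
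\end{IEEEproof}

\section{Upper Bound on the Capacity}\label{sec:upper}
We now show that no code beats store and forward when $s$ is large. The plan is to extract from an arbitrary code an assignment with few defects.

Fix a code of length $n$. A \emph{noise sequence} $\omega$ gives a value in $\Z_4$ to each of the $2n$ \emph{variables} $\xi_t,\eta_t$. Together with $M$ it determines all that the relay receives and sends, which we call the \emph{run} on $\omega$. We will compare several runs that share the same message.

Let $U$ be the collection of all data tables. In a run, let $Z$ be the packets that the relay reads, $z$ the packets that it sends, and $G$ the packets that reach $T_2$. The relay's inputs and all indices are functions of $(\omega,Z)$. For uniform $\omega$, define
\[
D=nN-H(G|\omega)\ge0,\qquad F=\E[\#\text{failures}],\qquad\Delta=D+F .
\]
Since $G$ is a function of $(U,\omega)$, and consists of $z$ and $n(N-W)$ other bits,
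\begin{equation}\label{unif}
H(U)\ge nN-D,\qquad H(z|\omega)\ge nW-D .
\end{equation}
We also have $H(Y^n|\omega,\zeta^n)\le nN-D+n$, and $H(Y^n|M,\omega,\zeta^n)$ is the expected number of jammed uses. Hence
\begin{equation}\label{rate}
I(M;Y^n)\le n(N+1-2^{-s})+2^{-s}\,\E[\#\{t:\ell_t\text{ is marked}\}]-D-F/2 .
\end{equation}
In this section, $O(\Delta)$ denotes a quantity whose expectation is at most $c\Delta$, where $c$ depends only on $\cS$. In particular, $c$ does not depend on $s$, $n$ or the code.

\subsection{Two Entropy Inequalities}
The first inequality says that two runs cannot send many equal packets unless they read many equal packets.

\begin{lemma}\label{lem:guess}
Let $\Omega$ be independent of $M$, and let $\Theta$ be a function of $(M,\Omega)$. Let $\omega$ be a uniform noise sequence determined by $\Omega$, and $\omega'$ a noise sequence determined by $(\Omega,\Theta)$. Use primes for the run on $\omega'$. Let $L_\cap$ be the expected total length of the packets read in both runs. If $\cR$ is a set of send slots determined by $(\Omega,\Theta,Z')$, and $L_r$ is the packet length of slot $r$, then
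\[
\E\sum_{r\in\cR}\bigl(L_r\mathbf 1\{z_r=z'_r\}-1\bigr)\le L_\cap+2D+2H(\Theta|\Omega).
\]
\end{lemma}
\begin{IEEEproof}
Put $h=H(\Theta|\Omega)$, and condition all entropies on $(\Omega,\Theta)$. By \eqref{unif}, $H(U)\ge nN-D-h$ and $H(z)\ge nW-D-h$.

The pair $(Z,Z')$ determines which packets were read, and leaves on average $nN-2nW+L_\cap$ bits of $U$ unread. So $H(Z,Z')\ge2nW-L_\cap-D-h$. Each of $Z,Z'$ has $nW$ bits, so $I(Z;Z')\le L_\cap+D+h$. As $z$ is a function of $Z$,
\[
H(z|Z')\ge nW-L_\cap-2D-2h .
\]
On the other hand, given $Z'$ we can describe $z$ by one bit for each $r\in\cR$, saying whether $z_r=z'_r$, followed by the packets that these bits leave undetermined. The expected length of this prefix code bounds $H(z|Z')$ from above.
\end{IEEEproof}

The second inequality is an approximate form of the common part of G\'acs and K\"orner \cite{GK}. Its proof by repeated conditioning is in the spirit of correlation rounding \cite{RT}.

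\begin{lemma}\label{lem:common}
Let $B=(B_r)$ and $B'=(B'_r)$ be finite vectors of finitely valued random variables. There is a vector $\check B$, a function of $B$, such that $H(\check B)\le2I(B;B')$ and
\[
\Pr\{B_r\ne\check B_r\}\le48\Pr\{B_r\ne B'_r\}\quad\text{for every }r .
\]
\end{lemma}
\begin{IEEEproof}
Build a decision tree as follows. At a node, condition on the answers so far, and look for a question $A=\mathbf 1\{B_r\in\mathcal J\}$ with $H(A)>0$ and $H(A|B')\le H(A)/2$. Ask it if there is one, and stop otherwise. The tree is finite, since each question splits the support of $B$. By the chain rule, the leaf $\Theta$ satisfies $H(\Theta)\le2I(\Theta;B')\le2I(B;B')$.

Now condition on a leaf. Let $\check B_r$ be the most likely value of $B_r$, and put $p=\Pr\{B_r\ne\check B_r\}$ and $\epsilon=\Pr\{B_r\ne B'_r\}$. Suppose $p>0$, and put $p'=\min(p,1/3)$. Some set $\mathcal J$ has $p'\le\Pr\{B_r\in\mathcal J\}\le1/2$. Indeed, if $p\le1/2$ we take the complement of $\check B_r$. Otherwise all atoms are below $1/2$, and some set has probability in $[1/3,1/2]$.

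For $x\le1/2$ we have $h_2(x/16)\le(x/16)\log(16e/x)\le h_2(x)/2$. If $\epsilon\le p'/16$, the question for $\mathcal J$ would therefore satisfy $H(A|B')\le h_2(\epsilon)\le H(A)/2$, and we would not have stopped. So $\epsilon>p'/16\ge p/48$. Average over the leaves.
\end{IEEEproof}

\subsection{The Relay Copies the Noise}
For a basic send slot $r$, write $\kappa_r(\omega)$ for the relay's symbol in the run on $\omega$. We show that it is nearly a copy of one noise variable.

We use the following extension of the theorem of Friedgut, Kalai and Naor \cite{FKN}, due to Alon, Dinur, Friedgut and Sudakov \cite[Lemma 2.4]{ADFS}. Let $f:\Z_4^\nu\to\{0,1\}$ have mean $\mu$, and let $\epsilon<\mu-\mu^2$ be its Fourier weight on the characters that involve two or more coordinates. Then some $\{0,1\}$-valued function of one coordinate differs from $f$ with probability at most $K\epsilon/(\mu-\mu^2-\epsilon)$, where $K$ is an absolute constant.

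\begin{lemma}\label{lem:dict}
For each basic send slot $r$ there are a variable $\phi_r$ and a permutation $\psi_r$ of $\Z_4$, both depending on $M$, such that for uniform $\omega$ independent of $M$,
\[
\sum_r\Pr\{\kappa_r(\omega)\ne\psi_r(\omega(\phi_r))\}=O(\Delta).
\]
\end{lemma}
\begin{IEEEproof}
Let $\Omega=(\omega^0,\omega^1,\omega^2,\omega^3)$, where independently for each variable the four values form a uniformly random ordering of $\Z_4$. Superscripts refer to the four runs. Every read index begins with a noise variable, so no packet is read in two of these runs. Say that $r$ \emph{collides} if $\kappa^0_r=\kappa^1_r$, and let $\beta$ be the expected number of collisions. We first show that $\beta=O(\Delta)$.

The counting in the proof of Lemma \ref{lem:guess} gives $I(Z^0;Z^1,Z^2,Z^3|\Omega)\le D$. Let $B'_r$ be a symbol missing from $\kappa^1_r,\kappa^2_r,\kappa^3_r$. It equals $\kappa^0_r$ unless two of the four symbols coincide, so $\sum_r\Pr\{\kappa^0_r\ne B'_r\}\le6\beta$. Apply Lemma \ref{lem:common} for each value of $\Omega$. This gives a vector $\check\kappa^0$ with $H(\check\kappa^0|\Omega)\le2D$ that differs from $\kappa^0$ in at most $288\beta$ slots on average. Define $\check\kappa^1$ in the same way, and put $\Theta=(\check\kappa^0,\check\kappa^1)$.

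Every collision lies in one of the sets
\[
\cR_0=\{r:\kappa^0_r\ne\check\kappa^0_r\},\qquad
\cR_1=\{r:\kappa^1_r\ne\check\kappa^1_r\text{ or }\check\kappa^0_r=\check\kappa^1_r\}.
\]
Here $\cR_i$ is determined by $(\Omega,\Theta,Z^i)$, $\E|\cR_0|\le288\beta$, and $\E|\cR_1|\le577\beta$. Lemma \ref{lem:guess} with $L_\cap=0$ gives
\[
L\,\E\,\#\{r\in\cR_i:z^0_r=z^1_r\}\le\E|\cR_i|+10D .
\]
At a collision, both runs use the same entry of the same offer table, so $z^0_r=z^1_r$ unless one of them fails at that time. Hence $\beta\le2dF+(865\beta+20D)/L$. Since $L\ge2048$, we get $\beta\le4dF+D$.

Now fix $M$ and $r$, and let $\beta_r$ be the conditional probability of a collision. For $a\in\Z_4$, let $f_a=\mathbf 1\{\kappa_r=a\}$, with mean $\mu_a$ and with Fourier weight $\epsilon_a$ on degrees two and higher. The transition from $\omega^0$ to $\omega^1$ has eigenvalue $(-1/3)^j$ on degree $j$, and $(-1/3)^j\ge-1/27$ for $j\ge2$. Therefore
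\[
\beta_r\ge\frac43\sum_a\Bigl(\mu_a-\frac14\Bigr)^2+\frac8{27}\sum_a\epsilon_a .
\]
Suppose that $\beta_r$ is below a small absolute constant. Then each $f_a$ is within distance $K'\beta_r$ of a Boolean function of one variable, with $K'$ absolute. That function has mean $1/4$, so it is the indicator of one value of the variable. The $f_a$ have disjoint supports, whereas such indicators for different variables overlap with probability $1/16$. So all four use the same variable, with distinct values. This defines $\phi_r$ and $\psi_r$ with error at most $4K'\beta_r$. For larger $\beta_r$, any choice has error at most a constant times $\beta_r$. Sum over $r$ and average over $M$.
\end{IEEEproof}

The variables $\phi_r$ and the labels $\ell_t$ depend on the message. We show next that they can be revealed at little cost.

\begin{lemma}\label{lem:fix}
With $\Omega$ as above, there is a function $\Theta=((\check\phi_r),(\check\ell_t))$ of $(M,\Omega)$ such that $H(\Theta|\Omega)\le2D$, and such that $\check\phi_r=\phi_r$ and $\check\ell_t=\ell_t$ with $O(\Delta)$ exceptions.
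\end{lemma}
\begin{IEEEproof}
Let $U_1$ consist of the data packets whose index begins with the value that $\omega^0$ or $\omega^1$ gives to the relevant variable, namely $\eta_t$ in lanes $\sigma_i,\tau_i$ and $\xi_t$ in the others. Let $U_2$ be the rest. By \eqref{unif}, $I(U_1;U_2|\Omega)\le D$.

An observer who knows $(\Omega,U_1)$ can simulate every run in the subcube $\prod_v\{\omega^0(v),\omega^1(v)\}$. For each basic send slot $r$, it finds an injective function of one variable that best approximates $\kappa_r$ on this subcube, and reports that variable. For each time, it reports the relay's label in the run on $\omega^0$. A second observer does the same with $U_2$, $\omega^2$ and $\omega^3$.

Injective functions of different variables disagree on at least half of a subcube. So an observer reports $\phi_r$ whenever the approximation of Lemma \ref{lem:dict} has error below $1/4$ on its subcube. A uniform point of the random subcube is a uniform noise sequence, so Markov's inequality shows that $O(\Delta)$ reported variables are wrong. A reported label equals $\ell_t$ unless a failure occurs. Apply Lemma \ref{lem:common} to the two reports, for each value of $\Omega$.
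\end{IEEEproof}

\subsection{Extracting an Assignment}
\begin{lemma}\label{lem:extract}
The variable $\Theta$ of Lemma \ref{lem:fix} determines an assignment of $\cS$ on $\{1,\dots,n\}$ that has bits $\check\ell_t$ and $O(\Delta)$ defects.
\end{lemma}
\begin{IEEEproof}
\emph{Step 1: a weight inequality.} Give each slot at time $t$ a \emph{support}, consisting of one or two variables. To find it, take the formula for the index of the slot, and replace $\ell'$ by $\check\ell_t$, the symbols $\xi,\eta$ by $\xi_t,\eta_t$, and each $\kappa(k)$ by $\check\phi_{(t,k)}$. For a set $\cT$ of variables, let $P(\cT)$ be the total weight of the read slots with support inside $\cT$, and $Q(\cT)$ that of the send slots. We claim that if $\cT$ is determined by $\Theta$, then
\begin{equation}\label{weights}
(1-1/L)\,\E\,Q(\cT)\le\E\,P(\cT)+O(\Delta).
\end{equation}

Take a fresh uniform $\omega$. Let $\omega'$ equal $\omega$ on $\cT$ and $\omega+1$ elsewhere. Each of the two is uniform and independent of $(M,\Omega)$. Call time $t$ \emph{regular} in the run on $\omega$ if there is no failure, $\check\ell_t=\ell_t$, and each basic send slot $r$ at time $t$ has $\check\phi_r=\phi_r$ and $\kappa_r=\psi_r(\omega(\phi_r))$. Define regularity for $\omega'$ likewise. By Lemmas \ref{lem:dict} and \ref{lem:fix}, each run has $O(\Delta)$ irregular times.

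At a time that is regular in both runs, a slot has the same index in both exactly when its support lies in $\cT$. For a send slot, the packets sent are then equal. Lemma \ref{lem:guess}, with $(\Omega,\omega)$ in place of $\Omega$ and with $\cR$ the send slots supported in $\cT$, gives \eqref{weights}.

\emph{Step 2: basic lanes.} Let $P_1(v)$ and $Q_1(v)$ be the total weights of the basic read and send slots with support $\{v\}$. Both are multiples of $2^{d_0}$, and the checking lanes have total weight $2^{d_0}-1$. Take $\cT=\{v:Q_1(v)>P_1(v)\}$. The support of a checking read slot at time $t$ contains $\xi_t$, so
\[
P(\cT)\le\sum_{v\in\cT}\bigl(P_1(v)+2^{d_0}-1\bigr).
\]
If $Q_1(v)=P_1(v)+j2^{d_0}$ with $j\ge1$, then
\[
(1-1/L)Q_1(v)-P_1(v)-2^{d_0}+1\ge j-(1+j)w/L\ge j/2 .
\]
By \eqref{weights}, $\sum_v(Q_1(v)-P_1(v))^+=O(\Delta)$. Since $\sum_vQ_1(v)=\sum_vP_1(v)$, we have $Q_1(v)=P_1(v)$ for all but $O(\Delta)$ variables.

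The basic read slots of $v$ lie in distinct lanes, so their weights form the binary expansion of $P_1(v)$. Any other way of writing that number as a sum of powers of two uses more terms. Basic read and send slots are equally numerous in total. It follows that all but $O(\Delta)$ variables $v$ are \emph{good}, meaning that the basic send slots with support $\{v\}$ are exactly one in each lane whose read index is of the kind of $v$. The remaining basic send slots are as numerous as the basic read slots of the remaining variables, so they number $O(\Delta)$.

Call a time $t$ \emph{good} if $\xi_t$ and $\eta_t$ are good, and every $\check\phi_{(t,k)}$ is good and belongs to a time before $t$. By causality, $\kappa_r$ agrees with $\psi_r(\omega(\phi_r))$ with probability only $1/4$ when $\phi_r$ does not belong to an earlier time. So all but $O(\Delta)$ times are good.

At a good time $t$, the supports of the send slots in lanes $\rho_i,\sigma_i,\tau_i$ have the form $\{\xi_{\rho_it}\}$, $\{\eta_{\sigma_it}\}$, $\{\eta_{\tau_it}\}$. This defines injective maps $\rho_i,\sigma_i,\tau_i$ on the good times. Extend them to permutations of $\{1,\dots,n\}$.

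\emph{Step 3: checking lanes.} The support of a checking slot at a good time is a pair $\{\xi_y,\eta_x\}$ of good variables. These pairs are the edges of a graph of degree at most $2d(d+1)$. Let $P_2(e)$ and $Q_2(e)$ be the weights of the checking read and send slots at good times with support $e$. Each lane contributes at most one slot to each sum, because the slot is determined by the lane and $\xi_y$.

Among the edges with $Q_2(e)>P_2(e)$, greedily choose an induced matching of the graph. It contains a fixed positive fraction of those edges. Let $\cT$ be its vertex set. Good variables have $Q_1=P_1$, and slots at other times have total weight $O(\Delta)$. So each chosen edge contributes at least $1-2w/L\ge1/2$ to $(1-1/L)Q(\cT)-P(\cT)$, up to a total error $O(\Delta)$. By \eqref{weights}, $O(\Delta)$ edges have $Q_2>P_2$. Since $\sum_eQ_2(e)=\sum_eP_2(e)$, only $O(\Delta)$ edges have $Q_2\ne P_2$.

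When $Q_2(e)=P_2(e)$, uniqueness of binary expansions shows that the same lanes contribute to both. Thus, for all but $O(\Delta)$ times $t$, the following holds. The time $t$ is good, and in each checking lane, with carrier $\rho_i$, the time $\rho_it$ is good and its read slot has the same support as the send slot at $t$.

\emph{Step 4: the constraints.} Let $b_i(t)$ be the bits of $\check\ell_t$. At a time $t$ as in Step 3, the lanes of kind 1 give $\rho_it=\sigma_it$. The other kinds then give
\begin{align*}
\sigma_i\sigma_jt&=\tau_lt&&\text{for }(i,j,l)\in\mathcal P,\\
b_i(t)&=b_j(\sigma_lt)&&\text{for }(i,j,l)\in\mathcal B,\\
b_i(t)=1&\Rightarrow\sigma_lt=\sigma_0t&&\text{for each constraint (E).}
\end{align*}
The second line uses $\tau_lt=\sigma_0\sigma_lt<\sigma_lt$, which makes the two choices in kind 3 different variables.

Define $\pi_i=\sigma_0^{-1}\sigma_i$. Suppose that $t$ and all the $\pi_jt$ are times as in Step 3. For a constraint (P), put $t'=\pi_jt$. Then
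\[
\sigma_0\sigma_it'=\tau_it'=\sigma_i\sigma_0t'=\sigma_i\sigma_jt=\tau_lt=\sigma_0\sigma_lt ,
\]
so $\pi_i\pi_jt=\pi_lt$. For a constraint (B), $b_j(\pi_lt)=b_j(\sigma_0\pi_lt)=b_j(\sigma_lt)=b_i(t)$. The constraints (E) are immediate, and (C) holds because $\check\ell_t$ is a label. So $t$ is not a defect, and there are $O(\Delta)$ defects.
\end{IEEEproof}

\begin{thm}\label{thm:cap}
If $\cS$ has density $\alpha$, then for all sufficiently large $s$,
\[
C(\cS,s)=N+1-2^{-s}(1-\alpha).
\]
\end{thm}
\begin{IEEEproof}
By \eqref{density} and Lemmas \ref{lem:fix} and \ref{lem:extract}, the expected number of marked $\ell_t$ is at most $\alpha n+c(D+F)$, with $c$ depending only on $\cS$. For $2^s\ge2c$, inequality \eqref{rate} gives $I(M;Y^n)\le n(N+1-2^{-s}(1-\alpha))$. Fano's inequality and Lemma \ref{lem:ach} finish the proof.
\end{IEEEproof}

{\it Discussion:} A code can earn extra marks by departing from store and forward. The linear bound shows that each extra mark costs a fixed amount of rate, however rare the departures are. A fixed small reward $2^{-s}$ therefore never pays for them, and the capacity records $\alpha$ to infinite precision.

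\section{A System with Uncomputable Density}\label{sec:system}
In this section we construct one finite system whose density encodes a given r.e.\ set. It is easier to describe it by a local rule.

\subsection{Local Rules}
A \emph{rule} consists of a finite set of generators of a free group, a finite set $B$ of group elements, a finite set of \emph{tags}, some of which are marked, and a set of allowed views. A \emph{configuration} is an action of the group on a finite nonempty set $V$, with a tag at each point. The \emph{view} from $x$ lists the tags of the points $\gamma x$, $\gamma\in B$, and the set $\{\gamma\in B:\gamma x=x\}$. A point is a defect if its view is not allowed. The density of a rule is defined as for systems.

\begin{lemma}\label{lem:convert}
From a rule one can compute a system and a constant $c$ with the following properties. Every configuration gives an assignment on the same set, with the same defects and marked points. Every assignment with $\delta$ defects gives a configuration on the same set, with at most $c\delta$ defects, whose marked points differ from those of the assignment in at most $\delta$ places. In particular, if the rule has density $\alpha$, so does the system.
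\end{lemma}
\begin{IEEEproof}
Enlarge $B$ so that it is symmetric, contains the identity and the generators, and is closed under taking subwords. Use a permutation $\pi_\gamma$ for each $\gamma\in B$, with the constraint $\pi_\gamma\pi_{\gamma'}x=\pi_{\gamma\gamma'}x$ whenever $\gamma,\gamma',\gamma\gamma'\in B$. Use bits to encode the tag of $x$ and a color of $x$ in $\{1,\dots,|B|\}$. Further bits copy the tag and color of each $\pi_\gamma x$, by constraints (B).

Let the bit $e_\gamma$ say that the color copied from $\pi_\gamma x$ equals that of $x$, and impose $e_\gamma(x)=1\Rightarrow\pi_\gamma x=x$. Require that the copied tags and the $e_\gamma$ form an allowed view, and that $b_1$ say whether the tag is marked. These Boolean conditions are expressed by constraints (C), with auxiliary bits for the gates of a circuit. Add unused symbols to equalize the numbers of permutations and bits.

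Given a configuration, the graph that joins $x$ to each $\gamma x\ne x$ has degree below $|B|$. A proper coloring of it gives the required assignment. Conversely, given an assignment, let each generator act by its $\pi$, and decode the tags, arbitrarily where the bits are invalid. If none of the points $\gamma x$, $\gamma\in B$, is a defect of the assignment, induction on length gives $\pi_\gamma x=\gamma x$. Then $e_\gamma(x)=1$ exactly when $\gamma x=x$, so the view from $x$ is allowed. Take $c=|B|$.
\end{IEEEproof}

The next theorem is the only deep result that we import.

\begin{thm}[Bowen, Chapman, Lubotzky and Vidick {\cite[Section 7]{BCLV}}, \cite{BCV}]\label{thm:AL}
There is an algorithm that maps a Turing machine to a rule with a single tag and a rational $\lambda>0$, such that the following holds. If the machine halts, there are configurations with an arbitrarily small fraction of defects. If it does not halt, at least a fraction $\lambda$ of the points of every configuration are defects.
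\end{thm}

The theorem is stated in \cite{BCLV} for a subgroup test, which is a probability distribution on finitely many conditions on $\{\gamma\in B:\gamma x=x\}$. The sofic value of a test is the supremum, over finite actions, of the probability that a random point passes a random condition. It is shown there to be $1$ if the machine halts and below $1-\lambda$ otherwise. Our rule is the conjunction of the conditions of positive probability.

Fix an r.e.\ set $\cA$. By Theorem \ref{thm:AL} and Lemma \ref{lem:convert}, we can compute from $e$ a system $\cS_e$ and a rational $\lambda_e\in(0,1)$. If $e\in\cA$, then $\cS_e$ has assignments with an arbitrarily small fraction of defects. Otherwise that fraction is always at least $\lambda_e$. We now merge all the $\cS_e$ into one rule.

\subsection{The Rule}
The configurations we intend are forests whose nodes are computation tableaux, with height equal to the width of the tableau. The nodes of one particular height jointly carry an assignment of $\cS_e$. Their ancestors at a much greater height are then marked.

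{\bf Levels.} An enumerator computes, in order, $\cS_1,\lambda_1,k_1,k'_1,\cS_2,\lambda_2,k_2,k'_2,\dots$, where $2\le k_1<k'_1<k_2<\cdots$ and
\begin{equation}\label{gap}
k'_e-k_e\ge e+\log(1/\lambda_e)+2^{2^{k_e}} .
\end{equation}
It writes these numbers in binary, and makes each of them larger than the space used until it is written down. We may assume that $\cS_e$ has at most $k_e$ symbols of each sort.

Call a pair $(k,a)$ of a \emph{level} $k\ge1$ and a \emph{status} $a$ \emph{admissible} in the following cases:
\[
a=0;\qquad a=1,\ k=k_e;\qquad a=2,\ k_e<k<k'_e;\qquad a=3,\ k=k'_e .
\]
A deterministic Turing machine confined to $k$ blank cells can decide whether $(k,a)$ is admissible. It runs the enumerator until a number at least $k$ appears or space runs out, and in the latter case the next number exceeds $k$. We let it accept with its head on the first cell.

When $a=1$ and $k=k_e$, the machine also goes through the constraints of $\cS_e$ before accepting. Each constraint has at most three indices and one of finitely many forms, counting the signs in (C). The machine puts \emph{pins} $1,2,3$ on the cells numbered by these indices, and then enters a \emph{check state} that names the form. It enters check states at no other time, and each pin is on at most one cell at any time.

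{\bf Tableaux.} Write a configuration of the machine as a row of $k$ \emph{skeleton symbols}. A skeleton symbol contains the tape symbol with its pins, the state if the head is there, the status, and flags \emph{first} and \emph{last} for the ends of the row. It also contains three flags that are constant along the row: \emph{bottom}, \emph{top}, and the parity of the time. Let $h$ be the number of skeleton symbols. For admissible $(k,a)$, the rows of the accepting computation, from bottom to top, form the \emph{tableau} of $(k,a)$. Its rows are distinct, so there are at most $h^k$ of them.

{\bf Generators and tags.} Let $m\ge4h$ be a power of two. The generators are $\sR,\sU,\sJ_0,\dots,\sJ_3$, $\sC_1,\dots,\sC_m$ and $\sT_1,\dots,\sT_m$. A tag consists of a skeleton symbol or the word \emph{idle}, four bits numbered $0$ to $3$, a child number, and a token number. Both numbers lie in $\{1,\dots,m\}$. A \emph{root} is a point that is first and bottom. The marked points are the roots of status $3$.

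Idle points are always allowed. At any other point $x$ we require the following.

\emph{(R1) Grid.}
\begin{itemize}
\item If $x$ is not last, then $\sR x$ is not idle and not first, and has the same status, bottom, top and parity as $x$. If $x$ is not first, the mirror condition holds for $\sR^{-1}x$.
\item If $x$ is bottom, it has the initial symbol for its position and even parity. Otherwise $\sU^{-1}x$ is not idle and not top.
\item If $x$ is first, it is top exactly when it holds the accepting state. No point holds a rejecting state.
\item If $x$ is not top, then $\sU x$ is not idle and not bottom. It has the same status and first and last flags as $x$, and the opposite parity. Its tape symbol and state are those that the machine computes from $x$ and its neighbors in the row. If $x$ is also not last, then $\sR\sU x=\sU\sR x$.
\end{itemize}

\emph{(R2) Wires,} required only in status $1$, for $j=1,2,3$.
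\begin{itemize}
\item The point $\sJ_jx$ has the same skeleton symbol as $x$. If $x$ is not last, then $\sJ_j\sR x=\sR\sJ_jx$, and $x$ and $\sR x$ have the same bit $j$.
\item If $x$ is not top, then $\sJ_0\sU x=\sU\sJ_0x$, and $x$ and $\sU x$ have the same bit $0$.
\item If $x$ carries pin $j$, then $\sJ_jx=\sJ_0x$, and bits $j$ and $0$ of $x$ are equal.
\item If $x$ holds a check state, the constraint of that form holds at $x$ for the permutations $\sJ_1,\sJ_2,\sJ_3$ and the bits $1,2,3$.
\end{itemize}

\emph{(R3) Forest,} required only at bottom points, for $j=1,\dots,m$.
\begin{itemize}
\item If $x$ is not last, then $\sC_jx$ is a bottom point. It is first exactly when $x$ is, and last exactly when $\sR x$ is. If $\sR x$ is not last either, then $\sR\sC_jx=\sC_j\sR x$.
\item If $x$ is first and not last, then the \emph{child} $\sC_jx$ has child number $j$. It has status $1$ or $2$ whenever $x$ has status $2$ or $3$.
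\item If $x$ is first and last, then $\sT_jx$ has token number $j$.
\end{itemize}

\subsection{Density of the Rule}
\begin{thm}\label{thm:dens}
The rule above has density $\alpha=\sum_{e\in\cA}m^{-k'_e}$.
\end{thm}
\begin{IEEEproof}
\emph{Configurations with few defects.} Fix $e_0$. For each $e\in\cA$ with $e\le e_0$, choose an assignment of $\cS_e$, on a set $X_e$, with a small fraction of defects. Let $|V|$ be a multiple of $m^{k'_{e_0}}\prod_e|X_e|$. For each $k\le k'_{e_0}$, place $|V|m^{-k}$ disjoint tableaux of level $k$ in $V$, and leave the other points idle. They fit, because $\sum_kk(h/m)^k<1$. Use status $1$, $2$ and $3$ on the levels from $k_e$ to $k'_e$ for the chosen $e$, and status $0$ elsewhere.

Arrange the tableaux in an $m$-ary forest, and give each tableau of level $1$ its own $m$ points of $V$ as tokens. Identify the tableaux of level $k_e$ with disjoint copies of $X_e$. On column $i$, let $\sJ_0$ act by $\pi_i$ and let bit $0$ be $b_i$, with the identity and $0$ on unused columns. On each row, let $\sJ_j$ and bit $j$ follow the column that carries pin $j$, with the identity and $0$ if there is none. Extend all these partial injections to permutations of $V$.

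The only defects are check cells in tableaux that correspond to defects in some $X_e$. The marked fraction is $\sum_{e\in\cA,\,e\le e_0}m^{-k'_e}$. This proves the first condition in the definition of density.

For the second condition, take any configuration, and let $\delta$ be its number of defects.

\emph{Broken roots.} From a root, scan rightward along even rows and leftward along odd rows, moving by $\sU$ at the end of each row. Stop at a defect or at the end of a top row. By (R1), the tag of the next point determines which move led to it, and a root is never a next point. So the scans are finite and pairwise disjoint, including their endpoints. Call a root \emph{broken} if its scan stops at a defect. There are at most $\delta$ broken roots.

For an unbroken root, the relation $\sR\sU=\sU\sR$ shows by induction that each row scanned is the image of the previous one under $\sU$. The scan therefore covers a defect-free copy of the tableau of an admissible pair. We call such a copy a \emph{block}.

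\emph{Counting blocks.} Let $N_k$ be the number of blocks of level $k$, and $N_k^+$ the number of those with nonzero status. Let $d_k$ be the number of broken roots that are children of blocks of level $k$. By (R3), a root is a child of at most one block, so $\sum_kd_k\le\delta$. An unbroken child of a block of level $k$ has level $k-1$, and the tokens of the blocks of level $1$ are all distinct. Hence
\begin{equation}\label{tree}
mN_1\le|V|,\qquad mN_k\le N_{k-1}+d_k,\qquad mN^+_k\le N^+_{k-1}+d_k\quad(k_e<k\le k'_e).
\end{equation}

\emph{Blocks that test $\cS_e$.} Let $e\notin\cA$ and $k=k_e$, and let $X$ be the set of blocks of level $k$ and status $1$. Put $r_k=2(h^k+k)+1$. Call a block \emph{clean} if no defect lies within distance $r_k$ of its root, in the graph of $\sR,\sU,\sJ_0,\dots,\sJ_3$. At most $12^{r_k+1}\delta$ blocks are not clean.

Let $x\in X$ be clean, and let $j\in\{1,2,3\}$. We claim that $\sJ_j$ maps row $t$ of $x$, cell by cell, onto row $t$ of a block in $X$. By (R2), the image is a row with the same skeleton symbols. If it is not bottom, (R1) gives a row below it, whose symbols determine those above, and we continue downward. No row of symbols can repeat, because each evolves deterministically into the top row. So in fewer than $h^k$ steps we reach a bottom row of width $k$ and status $1$. Its root is unbroken, since $x$ is clean. The image lies at height $t$ in this block, because the rows of a tableau are distinct. This proves the claim.

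If index $i$ occurs in a constraint, column $i$ carries a pin in some row. There $\sJ_0$ agrees with some $\sJ_j$. As $\sJ_0$ commutes with $\sU$, it maps column $i$ of $x$ onto column $i$ of a block, which we call $\pi_ix$. This map is injective on clean blocks, and we extend it to a permutation of $X$. For any block, let $b_i$ be bit $0$ of its column $i$.

By (R2) in the check rows, every constraint of $\cS_e$ holds at $x$ if $x$ and all the $\pi_ix$ are clean. At least $\lambda_e|X|$ points of this assignment are defects, so
\begin{equation}\label{no}
N^+_{k_e}=|X|\le B_e\delta,\qquad B_e=\lambda_e^{-1}(k_e+1)12^{r_{k_e}+1}.
\end{equation}

\emph{Counting marks.} A marked point is a broken root or the root of a block counted in some $N^+_{k'_e}$. For $e\in\cA$, iterating \eqref{tree} gives
\[
N^+_{k'_e}\le N_{k'_e}\le m^{-k'_e}|V|+\sum_{k\le k'_e}m^{-(k'_e-k+1)}d_k .
\]
The sum of these bounds over $e\in\cA$ is at most $\alpha|V|+\delta$. For $e\notin\cA$, \eqref{tree} and \eqref{no} give
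\[
N^+_{k'_e}\le2^{-(k'_e-k_e)}B_e\delta+\sum_{k_e<k\le k'_e}d_k .
\]
By \eqref{gap}, $2^{-(k'_e-k_e)}B_e\le2^{-e}$ for all large $e$. So these bounds sum to at most a constant times $\delta$. This proves \eqref{density}.
\end{IEEEproof}

{\it Discussion:} The constants $\lambda_e$ in Theorem \ref{thm:AL} tend to zero, so a false claim that $e\in\cA$ can be supported by very few defects. The long climb from level $k_e$ to level $k'_e$ makes the reward for that claim smaller still. One penalty per defect is then enough for all $e$ at once.

\section{Uncomputability of the Capacity}\label{sec:main}
We now combine the two constructions.

\begin{thm}\label{thm:main}
For every r.e.\ set $\cA$ of positive integers, there is a relay channel with finite alphabets and dyadic rational transition probabilities whose capacity is
\[
C=C_0+\sum_{e\in\cA}2^{-f(e)} .
\]
Here $C_0$ is a dyadic rational, and $f$ is a computable integer-valued function with $f(e+1)\ge f(e)+2$.
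\end{thm}
\begin{IEEEproof}
By Theorem \ref{thm:dens} and Lemma \ref{lem:convert}, some system has density $\sum_{e\in\cA}m^{-k'_e}$. Apply Theorem \ref{thm:cap}, and put $C_0=N+1-2^{-s}$ and $f(e)=s+k'_e\log m$.
\end{IEEEproof}

\begin{cor}
The Turing degrees of the capacities of finite relay channels with rational transition probabilities are exactly the r.e.\ degrees.
\end{cor}
\begin{IEEEproof}
By \eqref{multi}, the set of rationals below a capacity is r.e. Conversely, in Theorem \ref{thm:main} the set $\cA$ computes $C$. The terms after the $e$-th sum to at most $2^{-f(e)}/3$, so approximations to $C$ decide membership in $\cA$ for $e=1,2,\dots$ in turn.
\end{IEEEproof}

By a \emph{finite-letter formula} we mean the following. Take the variables of a fixed number of channel uses, and finitely many auxiliary variables with fixed finite alphabets. Maximize the minimum of finitely many rational linear combinations of their entropies, over the joint distributions that are consistent with the channel and satisfy finitely many non-strict linear inequalities between entropies, with rational coefficients. Markov and independence conditions are inequalities of this kind.

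\begin{cor}
There is one finite relay channel with rational transition probabilities whose capacity $C$ has all of the following properties.
\begin{enumerate}
\item $C$ is not computable, and knowing it is equivalent to solving the halting problem.
\item Every r.e.\ set of rational upper bounds on $C$ has infimum strictly greater than $C$.
\item No finite-letter formula has value $C$, even if it is designed for this channel alone.
\item No computable function of $j$ bounds the block length needed in \eqref{multi} to come within $2^{-j}$ of $C$.
\end{enumerate}
The same holds for the sum capacity of one finite two-way relay channel.
\end{cor}
\begin{IEEEproof}
Let $\cA$ be the halting set, which gives the first statement. Since $C$ is approximable from below, it is not approximable from above, which gives the second. If the value of a finite-letter formula is below a rational $q$, compactness gives a finite cover of the probability simplex by rational boxes, on each of which some constraint fails or the objective is below $q$. Such a cover can be found by search. So the value is approximable from above, which gives the third statement. A computable bound as in the fourth would make $C$ computable. For the two-way channel, let $x_2$ and $y_1$ take a single value.
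\end{IEEEproof}

\section{Conclusion}\label{sec:conc}
We found the exact capacity of a family of three-node relay channels, in terms of the density of a permutation system, and we built a system whose density encodes any given r.e.\ set. The capacity of one fixed finite relay channel is therefore as hard to compute as the halting problem. The limiting expression \eqref{multi} has no matching effective upper bound, and the capacity region of the discrete memoryless two-way relay channel has no finite-letter description in general.

Our channel has very large alphabets and a full-duplex relay, and the two-way example carries traffic in one direction only. The result says nothing about Gaussian channels, half-duplex relays, or the two-way channel without a direct link. It also remains open how small the alphabets can be, and whether every nonnegative real that is approximable from below is the capacity of a finite relay channel with rational transition probabilities.

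\end{document}
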